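\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\ext}{\mathrm{ex}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\one}{\mathbf{1}}

\title{Extremal numbers and cross-ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conlon, Lee and Sidorenko showed that the deletion lower bound for the extremal number $\ext(n,H)$ can be improved by a power of $n$ whenever $H$ violates Sidorenko's inequality. For graphs containing a cycle, no such hypothesis is believed to be necessary. However, for the complete bipartite graphs $K_{s,t}$ with $s$ large, which do satisfy the inequality, a polynomial improvement was known only when $t$ is at least exponential in $s$. We obtain one for all odd $s\geq 5$ and all $t\geq s^{C\sqrt{s}}$, where $C$ is an absolute constant. Our graphs are built from random multiplicative characters of a finite field, and their analysis rests on a lower bound for the rank of a group generated by cross-ratios.
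\end{abstract}

\section{Introduction}

For an $r$-uniform hypergraph (or \emph{$r$-graph}) $H$, let $\ext(n,H)$ be the largest number of edges that an $r$-graph on $n$ vertices can have without containing $H$. Taking a random $r$-graph and removing an edge from each copy of $H$ gives the \emph{deletion bound}
\begin{equation}\label{eq:deletion}
\ext(n,H)=\Omega\Big(n^{r-\frac{{\rm v}(H)-r}{{\rm e}(H)-1}}\Big).
\end{equation}
Call $H$ \emph{Sidorenko} if its homomorphism density in every $r$-graph $G$ is at least $p^{{\rm e}(H)}$, where $p$ is the homomorphism density of a single edge in $G$. Conlon, Lee and Sidorenko~\cite{CLS} proved that the exponent in~\eqref{eq:deletion} can be increased whenever $H$ is not Sidorenko, and Nie and Spiro~\cite{NS} sharpened the size of the gain. Following the recent disproof of Sidorenko's conjecture~\cite{OAI}, these results also apply to some bipartite graphs.

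One would like to remove the hypothesis. As Ferber, McKinley and Samotij~\cite{FMS} record, it is widely believed that, for every graph containing a cycle, one can gain a power of $n$ over the best bound obtained by applying~\eqref{eq:deletion} to a subgraph. The basic test case is the complete bipartite graph $K_{s,t}$ with $s\le t$, which is Sidorenko by H\"older's inequality. Here \eqref{eq:deletion} gives the exponent $2-\frac{s+t-2}{st-1}$, while the upper bound of K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST} has exponent $2-\frac1s$. The upper bound is attained when $t>(s-1)!$, by work of Koll\'ar, R\'onyai and Szab\'o~\cite{KRS} and Alon, R\'onyai and Szab\'o~\cite{ARS}, and when $t>9^{s+o(s)}$, by a theorem of Bukh~\cite{Bukh} (see~\cite{CLYY} for recent extensions). For $s$ large and $t$ subexponential in $s$, the best improvement on~\eqref{eq:deletion} that we know of is the factor $(\log n)^{1/(st-1)}$ from Bohman and Keevash's analysis of the $H$-free process~\cite{BK}. Our main result gives a polynomial improvement well below the exponential range.

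\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every odd $s\geq 5$ and every $t\geq s^{C\sqrt s}$,
\[
\ext(n,K_{s,t})=\Omega_{s,t}\Big(n^{2-\frac{s+t-2}{st-1}+\frac{1}{2st}}\Big).
\]
\end{theorem}

Thus, the conclusion of the Conlon--Lee--Sidorenko theorem holds for these graphs even though its hypothesis fails. The gain cannot be obtained by forbidding $K_{s-1,t}$ instead, since for $t\geq s^2$ the deletion exponent for $K_{s,t}$ already exceeds $2-\frac1{s-1}$. We do not settle the general problem: even values of $s$ and smaller values of $t$ are left open, for reasons discussed in Section~\ref{sec:concluding}.

As in~\cite{CLS}, there is a consequence for counting. Let $m_2(H)$ be the maximum of $\frac{{\rm e}(H')-1}{{\rm v}(H')-2}$ over the subgraphs $H'$ of $H$ with at least three vertices, so that $m_2(K_{s,t})=\frac{st-1}{s+t-2}$. By~\cite[Theorem~9]{FMS}, if $\ext(n,H)=\Omega(n^{2-1/m_2(H)+\varepsilon})$ for some $\varepsilon>0$, then there are $2^{O(\ext(n,H))}$ labelled $H$-free graphs on $n$ vertices for infinitely many $n$.

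\begin{corollary}
For $s$ and $t$ as in Theorem~\ref{thm:main}, there is a constant $C'=C'(s,t)$ such that, for infinitely many $n$, at most $2^{C'\ext(n,K_{s,t})}$ graphs on $\{1,\dots,n\}$ are $K_{s,t}$-free.
\end{corollary}

Our construction is modelled on F\"uredi's graphs~\cite{Fur} and the projective norm graphs~\cite{ARS}, with the fixed multiplicative subgroup in those constructions replaced by a random Bohr set. Every copy of $K_{s,t}$ forces a random event which depends only on the cross-ratios of $s+t$ points of a finite field. Many potential copies share the same event, and this is the source of the gain. Conlon, Pohoata and Zakharov~\cite{CPZ} exploited a related phenomenon, arising from multilinearity, for the Erd\H{o}s box problem. The difficulty in our setting is that the event becomes more likely when the cross-ratios satisfy multiplicative relations. Most of the paper is spent showing that configurations with many relations are sufficiently rare.

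\section{Lower bounds from cross-ratios}\label{sec:construction}

The \emph{cross-ratio}
\[
[x,x';y,y']:=\frac{(x-y)(x'-y')}{(x-y')(x'-y)}
\]
is invariant under M\"obius transformations and under exchanging the pairs $(x,x')$ and $(y,y')$. As usual, factors involving $\infty$ are omitted.

Let $k\subseteq L$ be algebraically closed fields of characteristic zero and let $s\ge3$. A \emph{configuration} consists of a set $X\subseteq L\cup\{\infty\}$ of size $s$ containing $0$, $1$ and $\infty$, together with a finite non-empty set $Y\subseteq L\setminus X$. Write $X^*:=X\setminus\{\infty\}$. Let $\Gamma(Y)$ be the subgroup of $L^\times/k^\times$ generated by the elements
\[
\frac{y-x}{y'-x}\qquad (x\in X^*,\ y,y'\in Y).
\]
It contains $[x,x';y,y']$ for all $x,x'\in X$ and $y,y'\in Y$. We write $\rho(Y)$ for the rank of $\Gamma(Y)$ and $\tau(Y)$ for the transcendence degree of $k(X^*\cup Y)$ over $k$. The next statement reduces our problem to a comparison of these two numbers.

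\begin{proposition}\label{prop:transfer}
Let $s,t\geq3$ and $\mu>0$. If every configuration with $|X|=s$ and $|Y|=t$ satisfies $\rho(Y)\geq\mu\,\tau(Y)$, then $\ext(n,K_{s,t})\geq n^{2-\frac1{\mu+1}-o(1)}$.
\end{proposition}

The deletion bound corresponds to $\mu=\frac{(s-1)(t-1)}{s+t-2}$. A generic configuration does slightly better, with $\rho=(s-1)(t-1)$ and $\tau=s+t-3$. In Section~\ref{sec:rank}, we show that every configuration keeps part of this advantage.

\begin{theorem}\label{thm:rank}
There is an absolute constant $C$ such that, if $s\geq5$ is odd and $t\geq s^{C\sqrt s}$, then every configuration with $|X|=s$ and $|Y|=t$ satisfies
\[
\rho(Y)\geq\left(\frac{(s-1)(t-1)}{s+t-2}+\frac{3s}{5t}\right)\tau(Y).
\]
\end{theorem}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Let $\mu$ be the constant in Theorem~\ref{thm:rank} and let $m:=\frac{st-1}{s+t-2}=s-\frac{(s-1)^2}{s+t-2}$. Then $\mu+1=m+\frac{3s}{5t}\leq s$, so
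\[
\frac1m-\frac1{\mu+1}\geq\frac{3s}{5t}\cdot\frac1{s^2}>\frac1{2st},
\]
and the result follows from Proposition~\ref{prop:transfer}.
\end{proof}

To prove Proposition~\ref{prop:transfer}, we need a standard estimate. Write $\|\cdot\|$ for the distance to $0$ in $\RR/\ZZ$.

\begin{lemma}\label{lem:characters}
Let $M\geq 20$ be an integer and let $\chi$ be a uniformly random homomorphism from $\FF_q^\times$ to $\RR/\ZZ$.
\begin{enumerate}[(a)]
\item If $g\neq1$, then $\|\chi(g)\|\leq 2/M$ with probability at most $1/2$.
\item If $\prod_{i=1}^m g_i^{c_i}\neq1$ for all non-zero $c\in\{-M,\dots,M\}^m$, then the probability that $\|\chi(g_i)\|\leq2/M$ for all $i$ is at most $(13/M)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
In (a), $\chi(g)$ is uniform on a subgroup of some order $h\geq2$, and $2\lfloor h/10\rfloor+1\leq h/2$. For (b), let $J:=\lfloor M/4\rfloor\geq M/5$ and $f(u):=J^{-2}|\sum_{j=1}^{J}e^{2\pi i ju}|^2$. Then $f\geq0$ and $f(u)\geq4/\pi^2$ for $\|u\|\leq2/M$. By the hypothesis and orthogonality of characters, $\prod_i f(\chi(g_i))$ has expectation $J^{-m}$. The probability is therefore at most $(\pi^2/(4J))^m\leq(13/M)^m$.
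\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:transfer}]
Fix a large integer $M$. Let $\ell$ tend to infinity and choose a prime $q$ with
\[
\tfrac12(M/26)^{\mu\ell}\leq q\leq(M/26)^{\mu\ell}.
\]
Implied constants may depend on $s,t$ and $M$. Take independent uniformly random homomorphisms $\chi_1,\dots,\chi_\ell:\FF_q^\times\to\RR/\ZZ$ and set
\[
\lambda(z):=\big(\lfloor M\chi_1(z)\rfloor,\dots,\lfloor M\chi_\ell(z)\rfloor\big)\in(\ZZ/M\ZZ)^\ell.
\]
Let $G$ be the bipartite graph between two copies of $\FF_q\times(\ZZ/M\ZZ)^\ell$ in which $(x,\alpha)$ in the first copy is joined to $(y,\beta)$ in the second when
\[
x\neq y\quad\text{and}\quad\alpha+\beta=\lambda(x-y).
\]
It has $n_\ell:=2qM^\ell$ vertices and $q(q-1)M^\ell\geq n_\ell^2M^{-\ell}/8$ edges.

Two distinct vertices with a common neighbour have different first coordinates. A copy of $K_{s,t}$, in either orientation, therefore gives $s+t$ distinct elements $x_1,\dots,x_s,y_1,\dots,y_t$ of $\FF_q$. The alternating sum of the values of $\lambda$ around a $4$-cycle is zero, so $\|\chi_h([x_i,x_1;y_j,y_1])\|\leq2/M$ for all $h,i,j$. Apply a M\"obius transformation to make $(x_1,x_2,x_3)=(\infty,0,1)$. We obtain a point $u=(x_4,\dots,x_s,y_1,\dots,y_t)$ of $U(\FF_q)$, where $U$ is the open part of affine $(s+t-3)$-space over $\ZZ$ on which the coordinates are distinct from each other and from $0$ and $1$. Moreover, the $N:=(s-1)(t-1)$ elements
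\[
g_{ij}(u):=\frac{y_j-x_i}{y_1-x_i}\qquad(2\leq i\leq s,\ 2\leq j\leq t)
\]
satisfy $\|\chi_h(g_{ij}(u))\|\leq2/M$ for all $h$. Call a point of $U(\FF_q)$ \emph{bad} if it has this property.

For $u\in U(\FF_q)$, let $R(u)$ be the set of $c\in\{-M,\dots,M\}^N$ with $\prod g_{ij}(u)^{c_{ij}}=1$, and let $m(u)$ be the codimension of its span in $\QQ^N$. There are $m(u)$ coordinates which support no non-zero vector of this span. By Lemma~\ref{lem:characters}(b), $u$ is bad with probability at most $(13/M)^{m(u)\ell}$. Since $g_{22}(u)\neq1$, it is also bad with probability at most $2^{-\ell}$.

We next count the points with $m(u)=m$. Fix a set $R\subseteq\{-M,\dots,M\}^N$ whose span has codimension $m$, and let $U_R\subseteq U$ be defined by the corresponding relations. The generic point of an irreducible component of $U_R$ over $k=\overline{\QQ}$ is a configuration for which $\tau$ is the dimension of the component and $\rho\leq m$. Hence, $U_R$ has dimension at most $m/\mu$ over $\overline\QQ$. As $U_R$ is given by fixed equations over $\ZZ$, the same holds over $\overline{\FF}_q$ for all large primes $q$, and so $|U_R(\FF_q)|=O(q^{m/\mu})$ (see~\cite[Lemma~1]{LW}). There are $O(1)$ choices for $R$. The expected number of bad points is therefore
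\[
O\Big(2^{-\ell}+\sum_{m=1}^N\big(q^{1/\mu}(13/M)^\ell\big)^m\Big)=O(2^{-\ell}).
\]
Thus, for every large $\ell$, some choice of characters makes $G$ free of $K_{s,t}$.

Finally, $\log (M^\ell)/\log n_\ell$ tends to $\log M/(\log M+\mu\log(M/26))$, which can be made arbitrarily close to $1/(\mu+1)$ by the choice of $M$. Since $n_{\ell+1}/n_\ell$ is bounded, adding isolated vertices gives the result for all large $n$.
\end{proof}

\section{Configurations of small rank}\label{sec:rank}

The main step towards Theorem~\ref{thm:rank} is to show that a configuration of small rank cannot have many points in a field of small transcendence degree. We use heights when the transcendence degree is $O(\sqrt s)$ and differentials when it is larger. After that, only configurations with a finite group of symmetries remain. Throughout this section, $s\geq5$ and all implied constants are absolute.

\subsection{Heights}

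General theorems on unit equations in function fields, such as that of Evertse and Zannier~\cite{EZ}, give bounds which are exponential in the rank. We need to divide the exponent by roughly $s$.

\begin{proposition}\label{prop:heights}
Let $\kappa\geq1$. If a configuration has $\rho(Y)\leq\kappa s$ and $\tau(\{y\})\geq1$ for all $y\in Y$, then $|Y|\leq(\kappa s)^{O(\kappa)}$.
\end{proposition}

We will represent the points of $Y$ by Euclidean vectors in such a way that all large subsets have almost the same normalised variance. This is in the spirit of Mumford's gap principle~\cite{Mum}. Related place-by-place arguments have recently been applied to the Erd\H{o}s--Tur\'an problem on prime factors of sums (see~\cite{dots} and its references). We then use the bound on the rank to find subsets of smaller and smaller variance.

First we reduce to one variable. Let $z_1,\dots,z_r$ be a transcendence basis of $k(X^*\cup Y)$ over $k$. Since $k$ is infinite, there are $c_2,\dots,c_r\in k$ such that the derivation $\partial/\partial z_1+\sum_{i\geq2}c_i\,\partial/\partial z_i$ kills no element of $(X^*\cup Y)\setminus k$. These elements are then transcendental over $k(z_2-c_2z_1,\dots,z_r-c_rz_1)$. Replacing $k$ by the algebraic closure of this field preserves the hypotheses of Proposition~\ref{prop:heights}. For the rest of this subsection, we assume those hypotheses and that $K:=k(X^*\cup Y)$ is a function field in one variable over $k$. Write $\Gamma:=\Gamma(Y)$ and $\rho:=\rho(Y)$.

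The letter $v$ will range over the places of $K/k$, viewed as valuations onto $\ZZ$, so that $\sum_v v(f)=0$ for $f\in K^\times$. The \emph{height} of $f$ is $h(f):=\sum_v\max(v(f),0)$, with $h(0):=0$. It is invariant under $\PGL_2(k)$ and subadditive for sums and products. For $y\in Y$, set
\[
m_v(y):=\max_{x\in X^*}v(y-x)\qquad\text{and}\qquad\psi(y):=\sum_vm_v(y).
\]
Since $\psi(y)=\sum_v(m_v(y)-v(y))$, we have $h((y-x)/y)\leq\psi(y)$ for every $x\in X^*$. This gives $h(y)\leq\psi(y)$, on taking $x=1$, and then $h(x)\leq2\psi(y)$. Writing $h_X:=\max_{x\in X^*}h(x)$, we get
\begin{equation}\label{eq:psi}
0<\tfrac13(h(y)+h_X)\leq\psi(y)\leq s(h(y)+h_X).
\end{equation}

\begin{lemma}\label{lem:scales}
There are $\psi_0>0$ and $S_0\subseteq Y$ with $|Y|\leq(\kappa s)^{O(1)}|S_0|$ such that $\psi_0\leq\psi(y)\leq2\psi_0$ for all $y\in S_0$.
\end{lemma}

\begin{proof}[\bf Proof]
The classes $[y]$ and $[1-y]$, for $y\in Y$, generate a subgroup $\Gamma'$ of $K^\times/k^\times$ of rank at most $\rho':=\rho+2$. For $y\in Y\setminus k$, consider the vector
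\[
\xi_y:=y\otimes[y]+(1-y)\otimes[1-y]\in K\otimes_\ZZ\Gamma'.
\]
It is non-zero, since $y\notin k$, and lies in the kernel of the $K$-linear map sending each $[f]$ to ${\rm d}f/f$. Go through $Y\setminus k$ in order of increasing height, selecting $y$ whenever $\xi_y$ is outside the span of the earlier vectors. At most $\rho'$ points $y_1,y_2,\dots$ are selected.

Suppose that $y$ is rejected when $y_1,\dots,y_j$ have been selected, and let $\omega:=\xi_{y_1}\wedge\dots\wedge\xi_{y_j}$. Then
\[
y\,(\omega\wedge[y])+(1-y)\,(\omega\wedge[1-y])=0.
\]
Also, $\omega\wedge[y]\neq0$, because ${\rm d}y/y\neq0$. Taking a suitable coordinate, we see that $y/(y-1)$ is a ratio of two polynomials over $\QQ$ of degree at most one in each of $y_1,\dots,y_j$. Hence, $h(y_j)\leq h(y)\leq\sum_{i\leq j}h(y_i)\leq\rho'h(y_j)$. By~\eqref{eq:psi}, the values of $\psi$ on $Y$ lie in at most $\rho'+1$ intervals of the form $[u,3s\rho'u]$, the extra interval accounting for $Y\cap k$. The lemma follows by the pigeonhole principle.
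\end{proof}

A \emph{disc at $v$} is a set $\{z\in K:v(z-z_0)\geq m\}$, where $z_0\in K$ and $m\in\ZZ$ is the \emph{level} of the disc. Two discs at $v$ are nested or disjoint, and no disc contains $\infty$. Two points $z,z'\in K$ share a disc of level $m$ exactly when $m\leq v(z-z')$. Therefore, whenever $\{x,x'\}$ and $\{y,y'\}$ are disjoint subsets of $K\cup\{\infty\}$,
\begin{equation}\label{eq:discs}
v([x,x';y,y'])=\sum_{D\text{ at }v}\big(\one_D(x)-\one_D(x')\big)\big(\one_D(y)-\one_D(y')\big).
\end{equation}

Call a disc \emph{occupied} if it meets $X$. For $y,y'\in Y$, let $d_v(y,y')$ be the number of occupied discs at $v$ which contain exactly one of $y$ and $y'$. We have
\begin{equation}\label{eq:max}
d_v(y,y')=\max_{x,x'\in X}v([x,x';y,y'])=\max_{x,x'\in X}\big|v([x,x';y,y'])\big|.
\end{equation}
Indeed, \eqref{eq:discs} shows that both maxima are at most $d_v(y,y')$. For equality, take $x$ in the smallest occupied disc containing $y$ but not $y'$, or $x=\infty$ if there is none, and choose $x'$ symmetrically.

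For $y\neq y'$, the number of unoccupied discs at $v$ containing both points is
\[
\delta_v(y,y'):=\max\big(0,v(y-y')-m_v(y)\big),
\]
while the number of occupied discs containing $y$ but not $y'$ is $\max(0,m_v(y)-v(y-y'))$. It follows that $d_v(y,y')=m_v(y)+m_v(y')-2v(y-y')+2\delta_v(y,y')$. With $d:=\sum_vd_v$ and $\delta:=\sum_v\delta_v$, we obtain
\begin{equation}\label{eq:distance}
d(y,y')=\psi(y)+\psi(y')+2\delta(y,y').
\end{equation}
Since $m_v(y)\geq v(y)$, we have $\delta(y,y')\leq h(1-y'/y)\leq\psi(y)+\psi(y')$. In particular,
\begin{equation}\label{eq:range}
2\psi_0\leq d(y,y')\leq12\psi_0\qquad\text{for distinct }y,y'\in S_0.
\end{equation}

Let $\phi(y):=(\one_D(y))_D$, where $D$ ranges over the finitely many occupied discs, at all places, that contain some but not all of $Y$. Then $d(y,y')=\|\phi(y)-\phi(y')\|_2^2$. For non-empty $S\subseteq Y$, write $\phi(S)$ and $\psi(S)$ for the averages of $\phi$ and $\psi$ over $S$, and let $V(S)$ be the average of $\|\phi(y)-\phi(S)\|_2^2$ over $y\in S$.

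\begin{lemma}\label{lem:variance}
If $S\subseteq Y$ and $|S|\geq s$, then $1-\frac1s\leq V(S)/\psi(S)\leq1+\frac4s$.
\end{lemma}

\begin{proof}[\bf Proof]
For four distinct points, let $\nu(xy|x'y')$ count the discs, at all places, which contain both points of one of the pairs $\{x,y\}$ and $\{x',y'\}$ and neither point of the other. Summing~\eqref{eq:discs} over $v$ gives $\nu(xy|x'y')=\nu(xy'|x'y)$. By permuting the points, all three pairings give the same value.

Suppose first that $|S|=s$. We sum the identity $\nu(xx'|yy')-\nu(xy|x'y')=0$ over all ordered pairs of distinct $x,x'\in X$ and distinct $y,y'\in S$. A disc containing $a$ points of $X$ and $b$ points of $S$ contributes
\begin{align*}
&a(a-1)(s-b)(s-b-1)+(s-a)(s-a-1)b(b-1)-2ab(s-a)(s-b)\\
&\qquad=(s-1)\big(s(a-b)^2-(a-b)(s-2b)-2b(s-b)\big).
\end{align*}
This equals $s(s-1)b(b-1)$ when $a=0$. It is always at least $-2(s-1)b(s-b)$, since $a-b$ is an integer and $|s-2b|\leq s$. Therefore,
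\[
s\sum_{y\neq y'}\delta(y,y')=s\sum_{D\text{ unoccupied}}b(b-1)\leq\sum_{D\text{ occupied}}2b(s-b)=\sum_{y\neq y'}d(y,y').
\]

For general $S$, let $\bar d$ and $\bar\delta$ be the averages of $d$ and $\delta$ over distinct pairs in $S$. Averaging over subsets of size $s$ gives $0\leq\bar\delta\leq\bar d/s$. By~\eqref{eq:distance}, $2\psi(S)\leq\bar d\leq2\psi(S)/(1-2/s)$. It remains to note that $V(S)=\frac12(1-1/|S|)\bar d$.
\end{proof}

We may assume from now on that $|S_0|\geq s$, as otherwise Proposition~\ref{prop:heights} follows from Lemma~\ref{lem:scales}. Then $\rho\geq1$, by~\eqref{eq:max} and~\eqref{eq:range}. The proof of the next lemma begins with a sampling argument of the kind used by Schechtman~\cite{Sch} for subspaces of $L_1$.

\begin{lemma}\label{lem:separate}
There is $\varepsilon\in(0,1)$ with $1/\varepsilon\leq(\kappa s\log|Y|)^{O(1)}$ such that every $S\subseteq S_0$ with $|S|\geq4$ has disjoint subsets $S_1$ and $S_2$, each of size at least $\varepsilon|S|$, with
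\[
\|\phi(S_1)-\phi(S_2)\|_2^2\geq\frac{\psi_0}{32\rho}.
\]
\end{lemma}

\begin{proof}[\bf Proof]
Each place extends to a linear functional on $\Gamma_\RR:=\RR\otimes\Gamma$, and $\|\gamma\|_1:=\sum_v|v(\gamma)|$ is a norm on this space. By Auerbach's lemma, there is a basis $\gamma_1,\dots,\gamma_\rho$ of unit vectors whose coordinate functionals have norm one. Then $p_v:=\frac1\rho\sum_j|v(\gamma_j)|$ defines a probability distribution on the places, and $|v(\gamma)|\leq\rho p_v\|\gamma\|_1$ for all $\gamma$. By~\eqref{eq:max} and~\eqref{eq:range}, $d_v(y,y')\leq12\rho\psi_0p_v$ for $y,y'\in S_0$.

Sample $v_1,\dots,v_N$ independently from this distribution and set $w_i:=1/(Np_{v_i})$ and $d_i:=w_id_{v_i}$. By Hoeffding's inequality and the union bound, for some $N=O(\rho^4\log|Y|)$ there is an outcome with
\begin{equation}\label{eq:sample}
\Big|\sum_{i=1}^Nd_i(y,y')-d(y,y')\Big|\leq\frac{\psi_0}{64\rho}\qquad\text{for all }y,y'\in S_0.
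\end{equation}
Fix this outcome and put $\varepsilon:=1/(96sN^2)$.

We now trim $S$. Start with $T:=S$. Let $\Delta_i$ be the $d_i$-diameter of the current set $T$ and let $I:=\{i:\Delta_i\geq\psi_0/(2N)\}$. If the same $x\in X^*$ attains the maxima defining $m_v(y)$ and $m_v(y')$, then $d_v(y,y')=|m_v(y)-m_v(y')|$. For each $i\in I$, we may therefore partition $T$ into at most $8s$ classes of $d_i$-diameter at most $\Delta_i/8$. Call a class \emph{heavy} if it has at least $\varepsilon|S|$ points. If there is an $i\in I$ for which no two points in heavy classes are at $d_i$-distance more than $\Delta_i/2$, delete from $T$ the classes for $i$ that are not heavy, and repeat.

Such a step at least halves $\Delta_i$, which starts at no more than $13\psi_0$. Each index is thus used at most $1+\log_2(26N)\leq6N$ times, and at most $48sN^2\varepsilon|S|=|S|/2$ points are deleted in all. The final set $T$ has at least two points, so~\eqref{eq:range} and~\eqref{eq:sample} give $\sum_{i}\Delta_i\geq3\psi_0/2$. Hence, $\sum_{i\in I}\Delta_i\geq\psi_0$.

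For $\gamma\in\Gamma_\RR$, let
\[
Q(\gamma):=\sum_{j\in I}\frac{(w_jv_j(\gamma))^2}{\Delta_j}.
\]
The vectors $(w_jv_j(\gamma)/\sqrt{\Delta_j})_{j\in I}$ form a subspace of $\RR^I$ of dimension at most $\rho$. The diagonal entries $\pi_j$ of the orthogonal projection onto it sum to at most $\rho$ and satisfy $(w_jv_j(\gamma))^2/\Delta_j\leq\pi_jQ(\gamma)$. Fix $i\in I$ with $\pi_i\leq\rho\Delta_i/\psi_0$.

There are distinct heavy classes $S_1,S_2$ for $i$ and points $y_1\in S_1$, $y_2\in S_2$ with $d_i(y_1,y_2)>\Delta_i/2$. Choose $x,x'\in X$ with $v_i([x,x';y_1,y_2])=d_{v_i}(y_1,y_2)$. For $y\in S_1$ and $y'\in S_2$, the identity
\[
[x,x';y,y']=[x,x';y,y_1]\,[x,x';y_1,y_2]\,[x,x';y_2,y']
\]
and~\eqref{eq:max} give $w_iv_i([x,x';y,y'])\geq\Delta_i/4$. Let $\gamma\in\Gamma_\RR$ be the average of $[x,x';y,y']$ over $S_1\times S_2$. Then $w_iv_i(\gamma)\geq\Delta_i/4$, and so $Q(\gamma)\geq\psi_0/(16\rho)$.

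Write $u:=\phi(S_1)-\phi(S_2)$ and let $j\in I$. By~\eqref{eq:discs},
\[
v_j(\gamma)=\sum_{D\text{ at }v_j}\big(\one_D(x)-\one_D(x')\big)u_D.
\]
A disc giving a non-zero term separates $x$ from $x'$ and splits $T$. For each such disc, take whichever of the disc and its complement contains $x$. These sets form a chain. A point of $T$ in the smallest and a point of $T$ outside the largest are separated by all of the discs, so there are at most $\Delta_j/w_j$ non-zero terms. By the Cauchy--Schwarz inequality,
\[
\sum_{j=1}^Nw_j\sum_{D\text{ at }v_j}u_D^2\geq Q(\gamma)\geq\frac{\psi_0}{16\rho}.
\]
Finally, $\|u\|_2^2=d(S_1,S_2)-\frac12d(S_1,S_1)-\frac12d(S_2,S_2)$, where $d(A,B)$ denotes the average of $d$ over $A\times B$. The left-hand side of the last display is the same expression with $\sum_jd_j$ in place of $d$. By~\eqref{eq:sample}, the two differ by at most $\psi_0/(32\rho)$, as required.
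\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:heights}]
Let $S\subseteq S_0$ have size at least $2s/\varepsilon$. While at least half of $S$ remains, apply Lemma~\ref{lem:separate} to the remaining set and remove one set $P\in\{S_1,S_2\}$ with $\|\phi(P)-\phi(S)\|_2^2\geq\psi_0/(128\rho)$, which exists by the triangle inequality. The removed sets and the final remainder partition $S$. Every part has size at least $\varepsilon|S|/2\geq s$; for the remainder, this is because it contains the set left behind in the last step. Summing over the parts $P$,
\[
\sum_P\frac{|P|}{|S|}V(P)=V(S)-\sum_P\frac{|P|}{|S|}\|\phi(P)-\phi(S)\|_2^2\leq V(S)-\frac{\psi_0}{256\rho}.
\]
Since $\sum_P\frac{|P|}{|S|}\psi(P)=\psi(S)\leq2\psi_0$, some part satisfies
\[
\frac{V(P)}{\psi(P)}\leq\frac{V(S)}{\psi(S)}-\frac1{512\rho}.
\]
By Lemma~\ref{lem:variance}, we can pass from $S$ to $P$ in this way at most $2560\rho/s\leq2560\kappa$ times in succession. Hence, $|S_0|\leq s(2/\varepsilon)^{2560\kappa+1}$. With Lemma~\ref{lem:scales}, this gives $|Y|\leq(\kappa s\log|Y|)^{O(\kappa)}$, which implies that $\log|Y|=O(\kappa\log(\kappa s))$.
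\end{proof}

\subsection{Differentials}

We return to an arbitrary algebraically closed field $L$ of characteristic zero. If $E$ is a subfield, then elements of $L$ are algebraically independent over $E$ exactly when their differentials in $\Omega_{L/E}$ are linearly independent. We treat differentials as linear forms, taking their powers in the symmetric algebra. The next lemma is the classical argument of Bol and Chern for bounding the rank of a web (see~\cite{CG}), applied to logarithms.

\begin{lemma}\label{lem:web}
Let $E\subseteq L$ be algebraically closed, let $A\subseteq E$ be finite and let $y_1,\dots,y_N\in L\setminus E$ generate a field of transcendence degree $r$ over $E$. Suppose that $({\rm d}y_1)^m,\dots,({\rm d}y_N)^m$ are linearly independent for all $m>m_0$. Then the elements $y_j-x$, with $x\in A$, generate a subgroup of $L^\times/E^\times$ of rank at least $N|A|-m_0(N-r)$.
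\end{lemma}

\begin{proof}[\bf Proof]
Let $K:=E(y_1,\dots,y_N)$. A transcendence basis gives commuting derivations $\partial_1,\dots,\partial_r$ of $K$ over $E$. The Taylor map $T(f):=\sum_\alpha(\partial^\alpha f)z^\alpha/\alpha!$ is a ring homomorphism from $K$ to $K[[z_1,\dots,z_r]]$ fixing $E$. The series $\eta_j:=T(y_j)-y_j$ has no constant term, and its linear term represents ${\rm d}y_j$. For $c=(c_{jx})\in K^{N\times A}$, let
\[
f_j(u):=\sum_{x\in A}c_{jx}\log\Big(1+\frac{u}{y_j-x}\Big)\in K[[u]].
\]
The derivatives $1/(u+y_j-x)$ have distinct poles, so $f_j=0$ only if $c_{jx}=0$ for all $x$.

Let $R$ be the $K$-space of those $c$ with $\sum_jf_j(\eta_j)=0$. Applying $T$ and taking logarithms shows that $R$ contains every integer vector $c$ with $\prod(y_j-x)^{c_{jx}}\in E$. It is therefore enough to prove that $\dim R\leq m_0(N-r)$. Let $R_m\subseteq R$ be the subspace on which every $f_j$ is divisible by $u^m$, so that $R_1=R$ and $\bigcap_mR_m=0$. Taking the coefficients of $u^m$ embeds $R_m/R_{m+1}$ in the space of linear relations among the $({\rm d}y_j)^m$. This space is zero for $m>m_0$. It always has dimension at most $N-r$, since $r$ of the ${\rm d}y_j$ are independent.
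\end{proof}

We will check the hypothesis using two well-known facts about powers of linear forms.

\begin{lemma}\label{lem:powers}
The $m$th powers of $N$ linear forms over $L$ are linearly independent in each of the following cases:
\begin{enumerate}[(a)]
\item every set of at most $j+1$ of the forms is independent and $N\leq jm+1$;
\item $m\geq3$, no two of the forms are proportional and they can be split into two independent sets.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
For (a), fix one form $\xi$ and split the others into $m$ groups of size at most $j$. For each group, choose a directional derivative which kills its members but not $\xi$. The product of these derivatives kills every $m$th power except $\xi^m$.

For (b), let the two sets be $B$ and $B'$. A non-trivial relation must involve some $\xi\in B'$. Apply a directional derivative which kills $B'\setminus\{\xi\}$ but not $\xi$. This expresses $\xi^{m-1}$ as a combination of $(m-1)$th powers of members of $B$. In coordinates extending $B$, such a combination has no mixed monomials. As $m-1\geq2$, $\xi$ is proportional to a member of $B$, a contradiction.
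\end{proof}

\subsection{Symmetries}

The parity of $s$ enters only through the following lemma. We use the classical fact (see, for example,~\cite{Bea}) that every finite subgroup of $\PGL_2(L)$ is conjugate to one of the standard cyclic, dihedral, tetrahedral, octahedral or icosahedral subgroups of $\PGL_2(k)$. The non-free orbits on the projective line have sizes $(1,1)$ for a non-trivial cyclic group, $(2,\ell,\ell)$ for the dihedral group of order $2\ell$, and $(4,4,6)$, $(6,8,12)$ and $(12,20,30)$ in the other three cases.

\begin{lemma}\label{lem:groups}
Let $s\geq5$ be odd and let $a$ be the transcendence degree of $k(X^*)$ over $k$. If a subgroup $G$ of $\PGL_2(L)$ of order $g$ preserves $X$ and has $\omega$ orbits on it, then
\[
g\big((s-1)a+\omega-1\big)\leq(s-1)(s-2).
\]
\end{lemma}

\begin{proof}[\bf Proof]
If $g=1$, this follows from $a\leq s-3$ and $\omega=s$. Otherwise, suppose that $X$ consists of $u$ free and $f$ non-free orbits. The field $k(X^*)$ is generated by the cross-ratios of $X$, so we may bound $a$ after any change of coordinate. With $G$ in standard form, the non-free orbits are defined over $k$ and each free orbit is determined by one point. Hence, $a\leq u$.

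If $G$ is cyclic, it consists of multiplications by roots of unity, and $gu=s-f>0$. Rescaling so that one free orbit contains $1$ gives $a\leq u-1$. The left-hand side is then at most $g(su-s+f)=(s-f)(s-g)$. For $g\geq3$, this is at most $s(s-3)$. For $g=2$, we have $f=1$ by parity, and it equals $(s-1)(s-2)$.

If $G$ is not cyclic, then, since $X$ has an orbit of odd size, $G$ is dihedral of order $2\ell$ with $\ell\geq3$ odd. Moreover, $X$ contains exactly one orbit of size $\ell$, and possibly the orbit of size $2$. The left-hand side is at most $sgu+g(f-1)$, which is either $s(s-\ell)$ or $s(s-\ell-2)+2\ell$. Both are at most $s(s-3)$.
\end{proof}

\subsection{The rank inequality}

We can now put the pieces together.

\begin{proof}[\bf Proof of Theorem~\ref{thm:rank}]
We must show that $\rho(Y)\geq(s-1-\theta)\tau(Y)$, where
\[
\theta:=\frac{(s-1)^2}{s+t-2}-\frac{3s}{5t}>0.
\]
We may therefore assume that $\rho(Y)<(s-1)\tau(Y)$. Adding to a non-empty set $Y'\subseteq Y$ a point which is transcendental over $k(X^*\cup Y')$ increases the rank by $s-1$. Hence,
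\begin{equation}\label{eq:extend}
\rho(Y)\geq\rho(Y')+(s-1)\big(\tau(Y)-\tau(Y')\big),
\end{equation}
and our assumption gives
\begin{equation}\label{eq:hereditary}
\rho(Y')<(s-1)\tau(Y')\qquad\text{for all non-empty }Y'\subseteq Y.
\end{equation}
In particular, $\tau(\{y\})\geq1$ for all $y\in Y$. Let $F\subseteq L$ be the algebraic closure of $k(X^*)$ and let $a\leq s-3$ be its transcendence degree over $k$.

\medskip
\noindent\emph{Step 1: there is $t_0=s^{O(\sqrt s)}$ such that every non-empty $Y'\subseteq Y$ with $\tau(Y')\leq3a+2$ has at most $t_0$ points.}

By~\eqref{eq:hereditary}, $\rho(Y')<(3a+2)s<3s^2$. If $a\leq200\sqrt s$, the claim follows from Proposition~\ref{prop:heights} with $\kappa=3a+2$. Suppose then that $a>200\sqrt s$. Choose $A\subseteq X^*$ of size $\lfloor a/2\rfloor$, let $E$ be the algebraic closure of $k(A)$ and set
\[
j:=\lceil\sqrt s\,\rceil,\qquad m:=\lfloor|A|/2\rfloor,\qquad N:=jm+1\leq s^2.
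\]
If $J\subseteq Y'$ has at most $j$ points, then the algebraic closure of $E(J)$ has transcendence degree at most $|A|+j<a$ over $k$, so some $x\in X^*$ is transcendental over it. As $y$ ranges over the points of $Y'$ in this closure, the elements $y-x$ are multiplicatively independent modulo $k^\times$. There are therefore at most $\rho(Y')+1\leq3s^2$ such points.

If $|Y'|>3s^2N^j$, we can thus greedily choose $N$ points of $Y'$ of which any $j+1$ are algebraically independent over $E$. Apply Lemmas~\ref{lem:powers}(a) and~\ref{lem:web} to these points. The group in Lemma~\ref{lem:web} is generated by the image of a subgroup of $\Gamma(Y')$ and $|A|$ further elements. Since $|A|\geq a/3$ and $m\geq a/5$, we get
\[
\rho(Y')\geq N(|A|-m)-|A|\geq\frac{jm|A|}2-a\geq\frac{a^2\sqrt s}{30}-a>5as\geq(3a+2)s,
\]
a contradiction. Hence, $|Y'|\leq3s^2N^j=s^{O(\sqrt s)}$.

\medskip
Now let $B\subseteq Y$ be a transcendence basis of $F(Y)$ over $F$ and let $b:=|B|$, so that $\tau(Y)=a+b$. For $z\in B$, let $Y_z$ be the set of points of $Y\setminus F$ which are algebraic over $F(z)$. These sets are disjoint. Let $W$ be the rest of $Y$. Let $\Lambda$ be the subgroup of $L^\times/F^\times$ generated by all $y-x$ with $y\in Y$ and $x\in X^*$. Then
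\begin{equation}\label{eq:Lambda}
\operatorname{rank}\Lambda\leq\rho(Y)+s-1<(s-1)(a+b+1).
\end{equation}

\medskip
\noindent\emph{Step 2: $|W|\leq t_0$.}

We may assume that $W$ is non-empty. Let $B'\subseteq W$ be a transcendence basis of $F(W)$ over $F$ and let $b':=|B'|$. By the definition of $W$, no two points of $B\cup B'$ have proportional differentials over $F$. Lemmas~\ref{lem:powers}(b) and~\ref{lem:web}, with $E=F$, $A=X^*$ and $m_0=2$, give $\operatorname{rank}\Lambda\geq(s-1)(b+b')-2b'$. By~\eqref{eq:Lambda}, $(s-3)b'<(s-1)(a+1)$, so $b'<2(a+1)$. Thus, $\tau(W)=a+b'\leq3a+2$ and Step~1 applies.

\medskip
\noindent\emph{Step 3: almost all points come from symmetries of $X$.}

For $z\in B$, let $\Lambda_z\subseteq\Lambda$ be generated by the $y-x$ with $y\in Y_z$ and $x\in X^*$. Each $\Lambda_z$ has rank at least $s-1$. The product of these groups is direct, since the differentials ${\rm d}z$ are independent. Call $z$ \emph{regular} if $\Lambda_z$ has rank exactly $s-1$. By~\eqref{eq:Lambda}, at most $s^2$ points of $B$ are not regular. Since $\tau(Y_z)=a+1$, Step~1 gives $|Y_z|\leq t_0$. Hence, all but at most $t_1:=(s^2+1)t_0$ points of $Y$ lie in sets $Y_z$ with $z$ regular. We choose $C$ so that
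\begin{equation}\label{eq:large}
t\geq s^2(s+t_1).
\end{equation}

Let $z$ be regular and $y\in Y_z$. The forms ${\rm d}y/(y-x)$ and the forms ${\rm d}z/(z-x)$, for $x\in X^*$, have the same $\QQ$-span in $\Omega_{L/F}$. Dividing ${\rm d}y/y$ by ${\rm d}y/(y-1)$ shows that $y\in F(z)$, and similarly $z\in F(y)$. Hence, $y=\sigma_y(z)$ for some $\sigma_y\in\PGL_2(F)$. For each $x\in X^*$, some power of $\sigma_y(z)-x$ is, up to a factor in $F^\times$, a product of powers of the $z-x'$ with $x'\in X^*$. Its zero and its pole therefore lie in $X$, so $\sigma_y$ preserves $X$.

\medskip
\noindent\emph{Step 4: the final count.}

Choose a regular $z$ with $|Y_z|$ as large as possible, and let $G$ be generated by the $\sigma_y$ with $y\in Y_z$. This group acts faithfully on $X$, so it has finite order $g\geq|Y_z|$. Consequently, $gb\geq t-t_1$. Let $\omega$ be the number of orbits of $G$ on $X$.

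As a rational function of $z$, the element $(\sigma_y(z)-x)/(z-x)$ has divisor $(\sigma_y^{-1}-1)([x]-[\infty])$. These divisors lie in the $(s-1)$-dimensional space of vectors in $\QQ^X$ with sum zero. Their orthogonal complement in this space consists of the $G$-invariant vectors and has dimension $\omega-1$. Hence, $\rho(Y_z)\geq s-\omega$. By~\eqref{eq:extend} and Lemma~\ref{lem:groups},
\begin{align*}
\rho(Y)&\geq s-\omega+(s-1)(b-1)=(s-1)\tau(Y)-\big((s-1)a+\omega-1\big)\\
&\geq(s-1)\tau(Y)-\frac{(s-1)(s-2)}g\geq\Big(s-1-\frac{(s-1)(s-2)}{t-t_1}\Big)\tau(Y),
\end{align*}
where the last step uses $g\,\tau(Y)\geq gb\geq t-t_1$. Finally, by~\eqref{eq:large} and $s\geq5$,
\[
\theta(t-t_1)\geq(s-1)^2-\frac{3s}5-\frac{s^2(s+t_1)}t\geq(s-1)^2-\frac{3s}5-1\geq(s-1)(s-2),
\]
which completes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

Some divisibility condition is needed in Theorem~\ref{thm:rank}. Suppose that $s\geq6$ and $t\geq12$ are multiples of $6$. Take $X$ and $Y$ to be generic unions of orbits of the dihedral group of order $6$, and then change coordinate so that $X$ contains $0$, $1$ and $\infty$. This configuration has $\tau=(s+t)/6$, while the invariance of cross-ratios under the group gives $\rho\leq(st-s-t)/6+1$. Hence, $\rho/\tau<\frac{(s-1)(t-1)}{s+t-2}$, and Proposition~\ref{prop:transfer} cannot beat the deletion bound for these $s$ and $t$.

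We know of no such obstruction when $s$ and $t$ are odd. The lower bound on $t$ is superpolynomial only because of Step~1, where the arguments by heights and by differentials meet at transcendence degree about $\sqrt s$. A polynomial bound for $t_0$ would give Theorem~\ref{thm:main} for all $t\geq s^{O(1)}$. The diagonal case seems to need a new idea.

\begin{question}
Let $s=t$ be odd and large. Does every configuration with $|X|=|Y|=t$ and $\tau(Y)\geq1$ satisfy $\rho(Y)>\frac{t-1}2\,\tau(Y)$?
\end{question}

Since $\tau(Y)\leq2t-3$, a positive answer would combine with Proposition~\ref{prop:transfer} to give $\ext(n,K_{t,t})=\Omega(n^{2-2/(t+1)+c})$ for some $c=c(t)>0$.

\end{document}
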